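\documentclass[oneside,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\e}{\mathrm e}
\newcommand{\1}{\mathbf 1}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\begin{document}
\title[Power bounds for polynomial progressions]{Power bounds for polynomial progressions\\ in local fields of every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

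\begin{abstract}
Let $P_1,\dots,P_m$ be polynomials over a local field whose degrees are distinct and not divisible by the characteristic. We show that a set of density $\varepsilon$ in a ball contains essentially at least the random number of progressions $x,x+P_1(y),\dots,x+P_m(y)$ at all but $O(\log(2/\varepsilon))$ of the large scales of $y$. Hence the count and the threshold in a theorem of Krause, Mirek, Peluse and Wright can both be taken polynomial in $\varepsilon$ rather than exponential, and the characteristic need not exceed the degrees. For monic polynomials with integral coefficients over $\F_q((t))$, or over $\mathbb Q_p$ with $p$ above the degrees, the exponents do not depend on the field. For polynomials vanishing at the origin we also remove the threshold, with a lower bound $\exp(-\varepsilon^{-o(1)})$, and we show that a power bound is then false.
\end{abstract}
\maketitle

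\section{Introduction}

The theorem of Bergelson and Leibman \cite{BL} extends Szemer\'edi's theorem to progressions $x,x+P_1(y),\dots,x+P_m(y)$ given by integer polynomials that vanish at the origin. For polynomials of distinct degrees, effective versions were found by Peluse \cite{P1} over finite fields, and by Peluse and Prendiville \cite{PP} and Peluse \cite{P2} over the integers. The continuous problem goes back to Bourgain \cite{B}, who counted the triples $x,x+y,x+y^d$ in a dense set of reals. Other triples were treated in \cite{DGR,CGL}. Krause, Mirek, Peluse and Wright then reached progressions of any length, over a general local field.

Let $\K$ be a local field. Normalise its absolute value and Haar measure so that $\mu(aE)=|a|\mu(E)$ and $\mu(B_1)=1$, where $B_r=\{x:|x|\le r\}$. For $\mathcal P=\{P_1,\dots,P_m\}\subset\K[y]$ and measurable $S\subseteq\K$, put
\[
\cN_S(r)=\mu^{\otimes2}\{(x,y)\in\K\times B_r:\ x,\,x+P_1(y),\dots,x+P_m(y)\in S\}.
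\]
We write $d_i=\deg P_i$ and $d=\max_id_i$.

\begin{theorem}[Krause, Mirek, Peluse and Wright \cite{KMPW}]\label{old}
Suppose that the $P_i$ have distinct degrees and vanish at $0$, and that the characteristic of $\K$ is zero or exceeds $d$. If $S\subseteq B_N$ and $\mu(S)\ge\varepsilon N$ with $\varepsilon$ small, then
\[
\cN_S(N^{1/d})\ge\varepsilon^{C\varepsilon^{-2m-2}}N^{1+1/d},\qquad\text{provided that}\quad N\ge\varepsilon^{-C'\varepsilon^{-2m-2}}.
\]
\end{theorem}

The exponential losses come from Bourgain's energy pigeonholing, which may try $\varepsilon^{-O(1)}$ scales before finding one with many progressions. The same loss occurs in later work of Krause and de Orellana \cite{KO}. We prove that only logarithmically many scales can fail. Our only assumption is
\begin{equation}\label{hyp}
1\le d_1<\dots<d_m=d,\qquad\text{no $d_i$ is divisible by the characteristic of $\K$}.
\end{equation}
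For instance, $y,y^3,y^5$ is allowed in characteristic two.

Let $q=2$ if $\K=\R$, let $q=4$ if $\K=\C$, and otherwise let $q$ be the size of the residue field. A \emph{scale} is an integer power of $q$. By the \emph{uniform case} we mean that $\K$ is non-archimedean, that it has positive characteristic or residue characteristic greater than $d$, and that the polynomials have integral coefficients and unit leading coefficients.

\begin{theorem}\label{main}
Assume \eqref{hyp} and let $0<\eta<1$. There is $C=C(\K,\mathcal P,\eta)$ with the following property. If $N\ge1$, $0<\varepsilon\le1$, and $S\subseteq B_N$ has $\mu(S)\ge\varepsilon\mu(B_N)$, then
\begin{equation}\label{popular}
\cN_S(r)\ge(1-\eta)\,\varepsilon^{m+1}\mu(B_N)\,r
\end{equation}
for all but at most $C\log_q(2/\varepsilon)$ of the scales $r\in[1,N^{1/d}]$. If the $P_i$ are monomials, this range may be enlarged to $(0,N^{1/d}]$. In the uniform case $C$ depends only on $d$ and $\eta$.
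\end{theorem}

The quantity $\varepsilon^{m+1}\mu(B_N)r$ is the count expected of a random set. Taking the largest scale for which \eqref{popular} holds, we obtain the following improvement of Theorem \ref{old}.

\begin{cor}\label{power}
Assume \eqref{hyp}. There is $C=C(\K,\mathcal P)$ such that, for $S$ as above,
\[
\cN_S(N^{1/d})\ge(\varepsilon/2)^{C}\mu(B_N)\mu(B_{N^{1/d}}),\qquad\text{provided that}\quad N\ge(2/\varepsilon)^C.
\]
For monomials it suffices that $N\ge1$. In the uniform case $C$ depends only on $d$.
\end{cor}

The uniformity has consequences for finite rings. If $p>d$, a set of density $\varepsilon$ in $\Z/p^n\Z$ contains $x,x+y^{d_1},\dots,x+y^{d_m}$ for a proportion at least $(\varepsilon/2)^{C(d)}$ of the pairs $(x,y)$, whatever $p$ and $n$ are. Also, no scale is exceptional when $\varepsilon>2q^{-1/C}$. With $N=1$ this recovers, for distinct degrees, the lower bound in the finite field theorem of \cite{P1}; for finite fields of low characteristic see \cite{AB}.

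Our second result removes the threshold on $N$.

\begin{theorem}\label{small}
Assume \eqref{hyp}, let $P_i(0)=0$ for all $i$, and let $\eta>0$. There is $C=C(\K,\mathcal P,\eta)$ such that, for every $N\ge1$ and every $S$ as above,
\[
\cN_S(N^{1/d})\ge\exp(-C\varepsilon^{-\eta})\,N^{1+1/d}.
\]
\end{theorem}

Section \ref{examples} tests these statements. The logarithm in Theorem \ref{main} is of the right order, and the exponent in Corollary \ref{power} must grow with $d$. A polynomial threshold on $N$ is necessary in that corollary, because for $N\le\varepsilon^{-1/2}$ the count can be as small as $\exp(-c\log^2(1/\varepsilon))$. We do not close the gap between this example and Theorem \ref{small}. Nor do we treat degrees divisible by the characteristic. A power bound there would give an exponential saving for corner-free sets in $\F_2^n\times\F_2^n$.

The analytic input is a Sobolev inequality in which each polynomial acts on its own coordinate. Call $R_1,\dots,R_m\in\K[v]$ a \emph{$\kappa$-family} if their degrees satisfy \eqref{hyp}, their coefficients lie in $B_1$, and their leading coefficients have absolute value at least $\kappa>0$. The \emph{cubes of level $\ell$} are the dyadic intervals or squares of side $2^{-\ell}$ if $\K$ is archimedean, and the cosets of $B_{q^{-\ell}}$ otherwise. Let $I_0$ be the cube of level $0$ containing $0$. A function on $\K$ is \emph{$\ell$-balanced} if some translate of it has mean zero on every cube of level $\ell$. Averages are written $\E$, and $e_1,\dots,e_m$ is the standard basis.

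\begin{theorem}[Sobolev inequality]\label{sobolev}
There are $C$ and $0<\sigma\le1/2$, depending only on $\K$ and $d$, such that the following holds. Let $R_1,\dots,R_m$ be a $\kappa$-family, let $\ell\ge0$ be an integer, and let $F_1,\dots,F_m$ be $1$-bounded functions on $\K^m$. Suppose that some $F_j$ is $\ell$-balanced in its $j$th variable, for all values of the other variables. Then
\[
\E_{u\in I_0^m}\Bigl|\E_{v\in B_1}\prod_{i=1}^mF_i(u+R_i(v)e_i)\Bigr|\le C\kappa^{-C}q^{-\sigma(\ell+1)}.
\]
In the uniform case $C$ and $\sigma$ depend only on $d$.
\end{theorem}

Over $\R$, inequalities of this kind are due to Christ, Durcik and Roos \cite{CDR} for $(v,v^2)$, and to Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW} for distinct degrees. Our proof follows the known scheme of PET induction \cite{BL} and degree lowering \cite{P1,PP}, in the multidimensional form of \cite{Ku,KMPWW}. The new point concerns small characteristic $p$. There, differencing lowers the base $p$ digit sum of an exponent rather than the degree (compare \cite{AB}), so the leading monomial need not be the last to survive. We repair this by substituting $v^a$ for $v$, where $ad_k=p^b-1$.

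To deduce Theorem \ref{main}, we show by an entropy count that $S$ looks like a set of dimension close to one below all but logarithmically many scales. Averaging entropy over scales is familiar from fractal geometry \cite{HS}. So is summing a smoothing estimate against a Frostman condition \cite{KOS,KO}. Here the $P_i(y)$ have very different sizes, and $S$ may be sparse between those sizes. We deal with this by resampling the intermediate digits of $x$, which is why Theorem \ref{sobolev} is needed in $m$ variables.

\section{Structure of the paper}

Sections \ref{fields}--\ref{prelim} collect tools. Section \ref{inverse} proves an inverse theorem, from which Theorem \ref{sobolev} is derived in Section \ref{sobsec}. Theorems \ref{main} and \ref{small} are proved in Sections \ref{implication} and \ref{smallsec}. Section \ref{examples} contains the examples.

\section{Background on local fields}\label{fields}

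Put $\varpi=1/2$ if $\K$ is archimedean. Otherwise let $\varpi$ be a uniformiser of $\OO=B_1$. Then $|\varpi|=q^{-1}$, and a cube $J$ of level $n$ has the form $a_J+\varpi^nI_0$. Let $E_n$ be the conditional expectation on the cubes of level $n$, and let $B=B_1-B_1$.

In the archimedean case let $\e(z)=e^{2\pi i\operatorname{Re}z}$, and let $\T$ be $\R/(2d+6)\Z$ or $\C/(2d+6)\Z[i]$. Otherwise let $\e$ be a character trivial on $\OO$ but not on $\varpi^{-1}\OO$, and let $\T=\OO$. The characters of the compact group $\T$ are $z\mapsto\e(\xi z)$ with $\xi\in\widehat\T$. Here $\widehat\T$ is a lattice in $\K$ in the first case and is $\K/\OO$ in the second, where the zero class has absolute value $0$. For $\lambda\ge1$ there are $O(\lambda)$ frequencies with $|\xi|\le\lambda$.

Until the end of Section \ref{sobsec} we fix a $\kappa$-family and adopt the following convention. Exponents, written $c$ or $O(1)$, depend only on $\K$ and $d$. The constants implicit in $\lesssim$ have the form $C\kappa^{-C}$ with $C=C(\K,d)$. In the uniform case $\kappa=1$, and all of these depend only on $d$.

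\begin{lemma}\label{sublevel}
Let $Q$ be a polynomial of bounded degree in a bounded number $n$ of variables, whose largest coefficient has absolute value $M>0$. Then $\{h\in B^n:|Q(h)|\le tM\}$ has measure $O(t^c)$.
\end{lemma}

\begin{proof}
If $n=1$, then $|Q(h)|\simeq M\prod_\alpha|h-\alpha|/\max(1,|\alpha|)$, where $\alpha$ runs over the roots. This is an equality in the non-archimedean case. For small $t$ the set is therefore covered by $\deg Q$ balls of radius $O(t^{1/\deg Q})$. For $n>1$, expand $Q$ in powers of $h_n$. Apply the induction hypothesis, with $t^{1/2}$, to the coefficient containing the largest term, and then apply the case $n=1$.
\end{proof}

\begin{lemma}\label{osc}
With $|\xi|=\max_j|\xi_j|$, we have $\bigl|\E_{v\in B_1}\e\bigl(\sum_j\xi_jR_j(v)\bigr)\bigr|\lesssim|\xi|^{-c}$.
\end{lemma}

\begin{proof}
Let $\Phi=\sum_j\xi_jR_j$. By \eqref{hyp} the derivatives $R_j'$ have the distinct degrees $d_j-1$. Solving a triangular system shows that $\Phi'$ has a coefficient of size $\gtrsim|\xi|$. For archimedean $\K$ the lemma is now the standard power decay of $\E_{v\in B_1}\e(\Phi(v))$ in the largest nonconstant coefficient of $\Phi$; see \cite[Section 3.1]{KMPW}.

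Otherwise let $|\xi|=q^a$. Suppose that $a\ge2$, and put $\rho=q^{-\lceil a/2\rceil}$. For $h\in B_\rho$ we have $\e(\Phi(v+h))=\e(\Phi(v)+\Phi'(v)h)$. The average over $h$ vanishes unless $|\Phi'(v)|\le\rho^{-1}\le|\xi|^{2/3}$, and Lemma \ref{sublevel} applies. The range $a\le1$ is trivial, except for $a=1$ in the uniform case. There the average is a normalised character sum over the residue field, whose phase has some degree $d_j$ prime to $q$. Weil's bound \cite{W} gives at most $(d-1)q^{-1/2}$.
\end{proof}

\section{Notation and basic tools}

For $f:\T\to\C$ let $\Delta_hf(z)=f(z+h)\overline{f(z)}$. For $h\in\T^s$ let $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_s}$. The Gowers norms are given by $\|f\|_{U^s}^{2^s}=\E_{h,z}\Delta_hf(z)$. For $1$-bounded $f$ and $n\ge0$, Parseval's identity gives
\begin{equation}\label{U2}
\|f\|_{U^{n+2}}^{2^{n+2}}\le\E_{h\in\T^n}\max_{\xi}|\E_z\Delta_hf(z)\e(\xi z)|^2.
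\end{equation}
When a coordinate $k$ is singled out, we write $x\in\T^m$ as $(x',z)$ with $z=x_k$, and $\Delta_h$ acts on $z$. We put $\|f\|_{k,s}=\E_{x'}\|f(x',\cdot)\|_{U^s}$, which is a translation invariant seminorm. A \emph{kernel} is a symmetric real measure $K$ on $\T$ of total variation at most $1$. Convolution in the $k$th variable is written $K*_kf$.

Let $\mathcal C$ denote complex conjugation. For $h^0,h^1\in\T^n$ and $\omega\in\{0,1\}^n$, let $h^\omega=(h_i^{\omega_i})_{i\le n}$. We use the Gowers--Cauchy--Schwarz inequality in the following form (see \cite[Section 4]{KMPW}): if each $g_i$ is $1$-bounded and independent of $h_i$, then
\begin{equation}\label{GCS}
\Bigl|\E_{h\in\T^n}G(h)\prod_{i=1}^ng_i(h)\Bigr|^{2^n}\le\E_{h^0,h^1}\prod_{\omega\in\{0,1\}^n}\mathcal C^{|\omega|}G(h^\omega).
\end{equation}

\section{Preliminaries}\label{prelim}

\subsection{Frequencies of low rank}
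The next lemma is a standard part of degree lowering \cite{PP,P2}.

\begin{lemma}\label{lowrank}
Let $n\ge1$ and $\varphi=\sum_{i=1}^n\varphi_i$, where $\varphi_i:\T^n\to\widehat\T$ is independent of $h_i$. If $f$ is $1$-bounded, then
$\E_h|\E_z\Delta_hf(z)\e(\varphi(h)z)|^2\le\|f\|_{U^{n+1}}$.
\end{lemma}

\begin{proof}
The left side equals $\E_z\E_{h,t}\Delta_t\Delta_hf(z)\prod_i\e(\varphi_i(h)t)$. For each $z$, apply \eqref{GCS} in the variables $(h,t)$ with $G=f(z+h_1+\dots+h_n+t)$.
\end{proof}

\subsection{The order of a polynomial}
Let $Q$ be a polynomial in $v$. Its coefficients may be vectors, and may depend polynomially on other indeterminates. Put $\partial_zQ(v)=Q(v+z)-Q(v)$. The \emph{order} of $Q$ is the largest $j$ for which
\[
L_Q(z_1,\dots,z_j)=\partial_{z_1}\cdots\partial_{z_j}Q
\]
is a nonzero polynomial. Polynomials not involving $v$ have order $0$. The \emph{leading form} $L_Q$ is independent of $v$, symmetric, and additive in each $z_i$. In particular, each of its monomials involves every $z_i$.

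In characteristic zero the order is the degree. In characteristic $p$, the order of $v^n$ is the sum $s$ of the base $p$ digits of $n$. Indeed, $v^n$ is a product of $s$ additive factors $v^{p^e}$. Its $s$-fold difference is the sum over all ways of assigning $z_1,\dots,z_s$ bijectively to these factors. The coefficient of each resulting monomial is the product of the factorials of the digits, which is nonzero modulo $p$.

Hence, in any characteristic, if $n\neq0$ in $\K$ and $v^n$ has order $D$, then $v^{n-1}$ has order $D-1$. So the coefficient of $z$ in $L_{v^n}(h_1,\dots,h_{D-1},z)$ is
\begin{equation}\label{separable}
n\,\partial_{h_1}\cdots\partial_{h_{D-1}}v^{n-1}\neq0.
\end{equation}

\begin{lemma}\label{additive}
Let $A$ be an additive polynomial of bounded degree with linear coefficient $a_1\ne0$. Suppose that its coefficients are bounded, and integral if $\K$ is non-archimedean. Then the image of $\mu|_B$ under $A:B\to\T$ has density $O(|a_1|^{-3})$.
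\end{lemma}

\begin{proof}
In characteristic zero $A(z)=a_1z$, and the claim is clear. In positive characteristic we must bound the index of the subgroup $A(\OO)$ of $\OO$. By Hensel's lemma it contains $\{|t|<|a_1|^2\}$. If $|a_1|<1$, the index is thus at most $q|a_1|^{-2}\le|a_1|^{-3}$. If $|a_1|=1$, the index equals the size of the kernel of $A$ on the residue field, which is at most $\deg A$.
\end{proof}

\section{The inverse theorem}\label{inverse}

In this section the $f_i$ are $1$-bounded functions on $\T^m$, and $0<\delta\le1$. For $0\le k\le m$ and measurable $\psi_{k+1},\dots,\psi_m:\T^m\to\widehat\T$, define
\[
\Lambda_k(f_0,\dots,f_k;\psi)=\E_{x\in\T^m}\E_{v\in B_1}f_0(x)\prod_{i=1}^kf_i(x+R_i(v)e_i)\ \e\Bigl(\sum_{j>k}\psi_j(x)R_j(v)\Bigr).
\]

\begin{theorem}\label{inv}
Let $K$ be a kernel and $1\le j\le m$. If $|\Lambda_m(f_0,\dots,K*_jf_j,\dots,f_m)|\ge\delta$, then $|\widehat K(\xi)|\gtrsim\delta^{O(1)}$ for some $\xi\in\widehat\T$ with $|\xi|\lesssim\delta^{-O(1)}$.
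\end{theorem}

\subsection{PET induction}

\begin{proposition}\label{pet}
If $k\ge1$ and $|\Lambda_k(f_0,\dots,f_k;\psi)|\ge\delta$, then $\|f_k\|_{k,s}\gtrsim\delta^{O(1)}$ for some $s$ with $2\le s=O(1)$.
\end{proposition}

\begin{proof}
\step1 We first make the leading monomial of $R_k$ dominant in order. If the characteristic $p$ is zero or exceeds $d$, put $a=\gamma=1$.

Otherwise, by \eqref{hyp}, there is a bounded $b\ge1$ such that $a=(p^b-1)/d_k$ is an integer. If $\gamma\in\OO$ and $v\in\OO^\times$ are independent and uniform, then $\gamma v^a$ is uniform on $\OO$. So we can fix $\gamma$ with $|\gamma|\ge\delta/2$ such that the form, averaged over the points $\gamma v^a$ only, has modulus at least $\delta/2$. The digit sum of $p^b-1$ exceeds that of every smaller nonnegative integer.

In both cases put $\widetilde R_i(v)=R_i(\gamma v^a)$ and $n=ad_k$, so that $n\ne0$ in $\K$. Let $D$ and $L$ be the order and the leading form of $v^n$. The leading coefficient $\beta$ of $\widetilde R_k$ satisfies $\delta^{O(1)}\lesssim|\beta|\le1$. The polynomials $\widetilde R_k-\beta v^n$ and $\widetilde R_1,\dots,\widetilde R_{k-1}$ have order less than $D$.

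\step2 We shall maintain an inequality
\begin{equation}\label{state}
\int_{B^t}\Bigl|\E_x\int w_h(v)F_h(x)\prod_{Q\in\mathcal Q}g_{Q,h}(x+Q(v;h))\,d\mu(v)\Bigr|\,d\mu^{\otimes t}(h)\gtrsim\delta^{O(1)}.
\end{equation}
All functions here are $1$-bounded, $w_h$ is supported in $B_1$, and $\mathcal Q$ is a list of vector polynomials of positive order in $v$. We treat $h$ as a tuple of indeterminates when computing orders. After shifting $x$ by $-\widetilde R_k(v)e_k$, we start with $t=0$, $F=f_k$, and the list
\[
Q_0=-\widetilde R_ke_k,\qquad Q_i=\widetilde R_ie_i-\widetilde R_ke_k\quad(1\le i<k).
\]
There is one departure from \eqref{state}, dealt with below: the factor attached to $Q_0$ has the form $g(x+Q_0(v),v)$, where $g(x,\cdot)$ is a constant times a polynomial phase of degree at most $ad$.

A \emph{move} uses a pivot $Q_*\in\mathcal Q$ of the largest order $J$. Shift $x$ by $-Q_*(v)$. Apply the Cauchy--Schwarz inequality in $(x,h)$, removing the factors for which $Q-Q_*$ has order $0$. Write the two copies of $v$ as $v$ and $v+h'$, and shift $x$ back. Every other factor survives and acquires a conjugate \emph{twin}, attached to
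\[
Q^+=Q+\partial_{h'}(Q-Q_*).
\]
This includes $F_h$, for which $Q=0$. If $J\ge2$, the twin of $F_h$ joins the list. If $J=1$, then $0^+=-L_{Q_*}(h')$ does not involve $v$, and we absorb this twin by replacing $F_h(x)$ with $F_h(x)\overline{F_h(x+0^+)}$. In either case \eqref{state} holds again, with $h_{t+1}=h'$.

We begin with $ad$ moves with pivot $Q_0$. In these the factor $g$ is kept, and is replaced by $g(x,v)\overline{g(x,v+h')}$ without creating a twin. Afterwards it no longer depends on its second argument, and $Q_0$ is an ordinary member of the list.

\step3 We claim that every member $Q$ of order $j$ satisfies
\begin{equation}\label{invariant}
L_Q(z)=\beta\sum_{\alpha\in\mathcal A_Q}\pm L(h_\alpha,z)\,e_k,
\end{equation}
where $\mathcal A_Q$ is a nonempty family of distinct $(D-j)$-element subsets of $\{1,\dots,t\}$ and $h_\alpha=(h_i)_{i\in\alpha}$. Such a sum is nonzero, since different terms involve different sets of variables.

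The claim holds initially with $j=D$. If $Q$ has order $J$, then $Q^+$ has the same order and leading form. Suppose that $J\ge2$ and that $Q$ has order $j<J$, allowing $Q=0$. Then $Q^+$ has order at most $J-1$, and its $(J-1)$-fold difference is
\[
\1_{j=J-1}L_Q(z)-L_{Q_*}(h',z).
\]
This has the form \eqref{invariant}, because the subsets coming from the second term contain the new index and the others do not. Thus $Q^+$ has order exactly $J-1$, and the claim follows.

\step4 The list can be emptied in $O(1)$ moves. To see this, let $\mathcal Q'$ be a sublist of members of order $J$ whose mutual differences have order at most $j$, and count twins of its members as members. We show by induction on $j$ that $\mathcal Q'$ can be emptied by $O_{j,|\mathcal Q'|}(1)$ moves with pivots in $\mathcal Q'$.

If $j=0$, one move suffices. If $j\ge1$, put two members in the same class when their difference has order less than $j$. A move with pivot in $\mathcal Q'$ places each twin of a member in the class of its parent, and at most doubles each class. So the induction hypothesis lets us empty the classes one after another.

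With $j=J$ this removes all members of order $J$, since by Step 3 no others are created. We repeat this for $J=D,D-1,\dots,1$.

\step5 The moves with $J=1$ come last, and there is at least one. Call their variables $z_1,\dots,z_s$, and let $h$ now denote the earlier variables. These moves do not change leading forms. When the list is empty, \eqref{state} therefore gives
\[
\int\!\!\int_{B^s}\bigl|\E_x\Delta_{A_1(z_1;h)}\cdots\Delta_{A_s(z_s;h)}f_k(x)\bigr|\,dz\,dh\gtrsim\delta^{O(1)},
\]
where each $A_i(z;h)$ is a sum $\beta\sum_\alpha\pm L(h_\alpha,z)$ as in \eqref{invariant}.

By \eqref{separable}, the coefficient of $z$ in $A_i$ is $\beta$ times a nonzero polynomial in $h$ with bounded integer coefficients. In the uniform case its nonzero coefficients are units, as they lie in $\F_p$ or equal $\pm d_k!$. By Lemma \ref{sublevel} we can fix $h$ so that the inner integral and all these linear coefficients are $\gtrsim\delta^{O(1)}$. Lemma \ref{additive} then gives $\E_{t\in\T^s}|\E_x\Delta_tf_k(x)|\gtrsim\delta^{O(1)}$. By the Cauchy--Schwarz inequality, $\|f_k\|_{k,s+1}\gtrsim\delta^{O(1)}$.
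\end{proof}

\subsection{Degree-lowering}
For $0\le k<m$, let $(\mathrm M_k)$ be the following statement:
\[
|\Lambda_k(f_0,\dots,f_k;\psi)|\lesssim\lambda^{-c}\quad\text{whenever $\max_j|\psi_j(x)|\ge\lambda$ for all $x$ with $f_0(x)\ne0$}.
\]
Lemma \ref{osc} gives $(\mathrm M_0)$.

\begin{proposition}\label{lower}
Let $1\le k\le m$, assume $(\mathrm M_{k-1})$, and let $K$ be a kernel. Suppose that $|\Lambda_k(f_0,\dots,f_{k-1},K*_kf_k;\psi)|\ge\delta$. Then there are $\xi\in\widehat\T$ and $f_0'$ with $|f_0'|=|f_0|$ such that
\[
|\xi|\lesssim\delta^{-O(1)},\qquad|\widehat K(\xi)|\,\bigl|\Lambda_{k-1}(f_0',f_1,\dots,f_{k-1};(\xi,\psi))\bigr|\gtrsim\delta^{O(1)}.
\]
\end{proposition}

\begin{proof}
Define $F_v$ by
\[
F_v(x+R_k(v)e_k)=f_0(x)\prod_{1\le i<k}f_i(x+R_i(v)e_i)\ \e\Bigl(\sum_{j>k}\psi_j(x)R_j(v)\Bigr).
\]
Put $F=\E_vF_v$ and $H=K*_kF$. The hypothesis says that $|\E_xHf_k|\ge\delta$. Hence
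\[
\Lambda_k(f_0,\dots,f_{k-1},K*_k\overline H;\psi)=\E_x|H|^2\ge\delta^2.
\]
Proposition \ref{pet} and the triangle inequality give $\|H\|_{k,s}\gtrsim\delta^{O(1)}$.

Suppose that $\|H\|_{k,n+2}\gtrsim\delta^{O(1)}$ for some $n\ge0$. By \eqref{U2} there are a measurable $\widehat\T$-valued function $\varphi(x',h)$ and a set $X\subseteq\T^{m-1}\times\T^n$ of measure $\gtrsim\delta^{O(1)}$ on which
\begin{equation}\label{largecoef}
|\E_z\Delta_hH(x',z)\e(\varphi(x',h)z)|\gtrsim\delta^{O(1)}.
\end{equation}
Remove the absolute value using a $1$-bounded factor $b(x',h)$ supported on $X$, and average over $(x',h)$. Every factor of $\Delta_hH$ other than $H(x',z+h_1+\dots+h_n)$ omits some $h_i$. Expand this one factor as an integral of translates of the $F_v$, and fix the translation $t$ by pigeonholing. If $n\ge1$, apply \eqref{GCS} in $h$ and H\"older's inequality in $(x,v)$. For every $n\ge0$ we get
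\begin{equation}\label{interchange}
\Bigl|\E_{h^0,h^1}\E_{x,v}\,\e(\Phi z)\prod_{\omega}\mathcal C^{|\omega|}\bigl[b(x',h^\omega)F_v(x+t_\omega e_k)\bigr]\Bigr|\gtrsim\delta^{O(1)},
\end{equation}
where $t_\omega=t+\sum_ih_i^{\omega_i}$ and $\Phi=\sum_\omega(-1)^{|\omega|}\varphi(x',h^\omega)$.

Fix $h^0,h^1$ and replace $x$ by $x+R_k(v)e_k$, which leaves $x'$ unchanged. The average over $(x,v)$ becomes a form $\Lambda_{k-1}$ in which the frequency of $R_k$ is $\Phi$. By $(\mathrm M_{k-1})$, the points with $|\Phi|\ge\lambda$ contribute $\lesssim\lambda^{-c}$ to \eqref{interchange}. Choose $\lambda\lesssim\delta^{-O(1)}$ so that this is at most half of the lower bound.

Only $O(\lambda)$ values of $\Phi$ remain. So there are $h^1$, a frequency $\xi$ with $|\xi|\le\lambda$, and a set of points $(x',h^0)\in X$ of measure $\gtrsim\delta^{O(1)}$, on which
\[
\varphi(x',h^0)=\xi-\sum_{\omega\ne0}(-1)^{|\omega|}\varphi(x',h^\omega).
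\]
If $n\ge1$, each term on the right omits a coordinate of $h^0$. Then \eqref{largecoef} and Lemma \ref{lowrank} give $\|H\|_{k,n+1}\gtrsim\delta^{O(1)}$.

We can therefore descend to $n=0$, where the conclusion is
\[
\delta^{O(1)}\lesssim\E_{x'}|\E_zH(x',z)\e(\xi z)|=|\widehat K(\xi)|\,\E_{x'}|\E_zF(x',z)\e(\xi z)|.
\]
The last average equals $\Lambda_{k-1}(f_0',f_1,\dots,f_{k-1};(\xi,\psi))$, where $f_0'(x)=b'(x')\e(\xi z)f_0(x)$ for a suitable unimodular $b'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inv}]
Take the kernel in Proposition \ref{lower} to be the point mass $\delta_0$. This shows that $(\mathrm M_{k-1})$ implies $(\mathrm M_k)$, so all these statements hold. Now apply the proposition with $\delta_0$ for $k=m,\dots,j+1$, and then with $K$ for $k=j$.
\end{proof}

\section{Sobolev estimates}\label{sobsec}

\begin{proof}[Proof of Theorem \ref{sobolev}]
Let $K=\frac12(\delta_0-\nu_\rho)$, where $\nu_\rho$ is the uniform probability measure on $B_\rho$. We remove the absolute value in the theorem by a $1$-bounded function $f_0$ supported on $I_0^m$.

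If $\K$ is non-archimedean, take $\rho=q^{-\ell}$. Then $F_j=2K*_jF_j$, and $\widehat K(\xi)=0$ unless $|\xi|\ge q^{\ell+1}$. Theorem \ref{inv} gives the result.

If $\K$ is archimedean, take $\rho=q^{-\ell/2}$, so that $B_\rho$ has Euclidean radius $2^{-\ell/2}$. The sets $I_0+R_i(B_1)+B_1$ lie in the centred fundamental domain of $\T$. We restrict the $F_i$ to the $m$th power of this domain and regard them as functions on $\T^m$. In an average of $F_j$ over a translate of $B_\rho$, only the cubes meeting its boundary contribute. Thus $F_j=2K*_jF_j+O(2^{-\ell/2})$ at all points that occur. Since $|\widehat K(\xi)|\lesssim2^{-\ell/2}(1+|\xi|)$, Theorem \ref{inv} again gives the result.
\end{proof}

\begin{cor}\label{onedim}
Let $n_1,\dots,n_m\ge n_*$ be integers, and let $U$ be a finite union of cubes of level $n_*$. Let $g_1,\dots,g_m$ be $1$-bounded functions on $\K$, with $E_{n_j+\ell}g_j=0$ for some $j$ and some $\ell\ge0$. Then
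\[
\int_U\Bigl|\E_{v\in B_1}\prod_ig_i(x+\varpi^{n_i}R_i(v))\Bigr|\,d\mu(x)\le C\kappa^{-C}q^{-\sigma(\ell+1)}\mu(U).
\]
\end{cor}

\begin{proof}
Apply Theorem \ref{sobolev} to $F_i(u)=g_i(x+\sum_l\varpi^{n_l}u_l)$. Then integrate over $x\in U-\sum_l\varpi^{n_l}I_0$, a set of measure $O_m(\mu(U))$.
\end{proof}

\section{The implication Theorem \ref{sobolev} $\Longrightarrow$ Theorem \ref{main}}\label{implication}

Let $0<\theta<1/2$ be small in terms of $\eta$ and $m$. The constants in $O(\theta)$ and $O(\sqrt\theta)$ will depend only on $m$. Other constants may depend on $\K$, $\mathcal P$ and $\theta$, but in the uniform case only on $d$ and $\theta$.

\step1 \emph{Normalisation.}
Let $r=q^k$, where $k\ge0$, or where $k\in\Z$ if the $P_i$ are monomials. For a constant integer $w\ge0$, put
\[
n_i=-d_ik-w,\qquad R_i(v)=\varpi^{-n_i}P_i(\varpi^{-k}v).
\]
The coefficient of $v^j$ in $R_i$ is $\varpi^{w+(d_i-j)k}$ times that in $P_i$. So for large $w$ the $R_i$ form a $\kappa$-family, with $\kappa$ independent of $k$. In the uniform case take $w=0$.

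If $\K$ is archimedean, fix an integer $w_0$ with $2^{-w_0}\le\theta$. Take $w$ so large that $R_i(v)$ has Euclidean length less than $2^{-w_0}$ for $v\in B_1$. Choose $n_*$ with $q^{-n_*}\simeq N$ so that the union $U$ of the cubes of level $n_*$ meeting $B_N$ satisfies $\mu(U)\le(1+\theta)\mu(B_N)$. If $\K$ is non-archimedean, let $w_0=0$, $U=B_N$ and $q^{-n_*}=\mu(B_N)$.

Write $f_n=E_n\1_S$. Let $\PP$ be the uniform probability measure on $S$, with expectation $\E_\PP$. After discarding a null set, all $f_n$ are positive on $S$. For $n\ge n_*$ we have
\begin{equation}\label{reciprocal}
\E_\PP(1/f_n)\le\mu(U)/\mu(S)\le2/\varepsilon.
\end{equation}

\step2 \emph{The exceptional scales.}
Let $0<\tau\le\sigma/(6m)$ be a constant to be chosen in Step 4. Call $x\in S$ \emph{regular at level $n$} if $f_{n+j}(x)\le q^{\tau j}f_n(x)$ for all $j\ge0$. We claim that
\begin{equation}\label{fewbad}
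\sum_{n\ge n_*}\PP(x\text{ is not regular at level }n)\lesssim_\tau\log_q(2/\varepsilon).
\end{equation}

Put $t_n=f_{n+1}/f_n$ and $\lambda=\frac\tau2\log q$. If regularity fails at level $n$ with witness $j$, then
\[
\sum_{n\le l<n+j}(\log t_l-\lambda)_+>\lambda j.
\]
Selecting such intervals greedily from the left, we cover the irregular levels of $x$ by disjoint ones. So $x$ has at most $\lambda^{-1}\sum_{n\ge n_*}(\log t_n-\lambda)_+$ irregular levels.

Since $\lambda\ge\frac\tau2\log2$, we have $t(\log t-\lambda)_+\lesssim_\tau t\log t-t+1$ for all $t\ge0$. Therefore
\[
\E_\PP(\log t_n-\lambda)_+=\frac1{\mu(S)}\int f_nt_n(\log t_n-\lambda)_+
\lesssim_\tau\frac1{\mu(S)}\int f_n(t_n\log t_n-t_n+1)=\E_\PP\log t_n.
\]
The sum of the right side over $n\ge n_*$ telescopes and is at most $\E_\PP\log(1/f_{n_*})$. By Jensen's inequality and \eqref{reciprocal}, this is at most $\log(2/\varepsilon)$. This proves \eqref{fewbad}.

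Let $L\ge0$ be the least integer with $q^{\tau(L+1)}\ge1/(\theta\varepsilon)$, so that $L\lesssim_\tau\log_q(2/\varepsilon)$. Call a scale $q^k\le N^{1/d}$ \emph{exceptional} if one of the following holds:
\begin{enumerate}
\item $|k|<2L$;
\item $\min_in_i<n_*$;
\item for some $i$, the probability of being irregular at level $n_i$ exceeds $\theta$.
\end{enumerate}
The second condition holds for $O(1)$ values of $k$, and for none in the uniform case. Each map $k\mapsto n_i$ is injective. So by \eqref{fewbad} there are $O_\tau(\log_q(2/\varepsilon))$ exceptional scales. We fix any other scale $r=q^k$ and prove \eqref{popular}.

Let $G$ be the set of $x\in S$ that are regular at every level $n_i$ and satisfy $f_{n_i}(x)\ge\theta\varepsilon$ for every $i$. By \eqref{reciprocal}, $\PP(G)\ge1-3m\theta$. The functions $g_i=\1_G/f_{n_i}$, taken to be zero off $G$, satisfy
\begin{equation}\label{frostman}
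0\le g_i\le q^{\tau(L+1)},\qquad E_{n_i+j}g_i\le q^{\tau j}\quad(j\ge0).
\end{equation}
Consequently, if $\phi\ge0$ is constant on the cubes of level $n_i+j$, then
\begin{equation}\label{compare}
\E_\PP(\1_G\phi)\le q^{\tau j}\,\E_\PP(E_{n_i}\phi).
\end{equation}

\step3 \emph{Smoothing relative to $S$.}
Define
\[
T_\ell(x)=\E_{y\in B_r}\prod_i(E_{n_i+\ell}g_i)(x+P_i(y)),\qquad T(x)=\E_{y\in B_r}\prod_ig_i(x+P_i(y)).
\]
We shall prove that
\begin{equation}\label{relative}
\E_\PP\1_G|T-T_\ell|\le C_1q^{-\sigma(\ell+1)/2}\qquad(\ell\ge0),
\end{equation}
where $C_1\ge1$ is independent of $\varepsilon$ and $\tau$.

Suppose first that $\ell\ge L$. Write $T-T_\ell$ as a sum of $m$ averages, the $j$th of which contains $g_j-E_{n_j+\ell}g_j$. All the functions involved are bounded by $q^{\tau(\ell+1)}$, and so is $\mu(U)/\mu(S)$. Corollary \ref{onedim} gives the bound $O(q^{((m+1)\tau-\sigma)(\ell+1)})$, which suffices.

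It remains to show that $\E_\PP\1_G|T_\ell-T_{\ell-1}|\lesssim q^{-\sigma\ell/2}$ for $1\le\ell\le L$. This difference is a sum of $m$ averages
\[
M(x)=\E_{y\in B_r}\prod_ih_i(x+P_i(y)).
\]
In each of them $|h_i|\le q^{\tau\ell}$, the function $h_i$ is constant on cubes of level $n_i+\ell$, and $E_{n_j+\ell-1}h_j=0$ for some $j$.

The levels $n_i$ are at least $2\ell$ apart. We take them in the order $n_m<\dots<n_1$; if $k<0$, the indices below are to be read in reverse. A point $x$ determines a chain of cubes containing it,
\[
J_m\supseteq J_m'\supseteq J_{m-1}\supseteq\dots\supseteq J_1\supseteq J_1',
\]
where $J_i$ has level $n_i$ and $J_i'$ has level $n_i+2\ell$. Writing $x=a_{J_i}+\varpi^{n_i}u_i$ with $u_i\in I_0$, we have $M(x)=M(\mathbf J,u)$, where
\[
M(\mathbf J,u)=\E_{v\in B_1}\prod_ih_i\bigl(a_{J_i}+\varpi^{n_i}(u_i+R_i(v))\bigr).
\]
Let $M^*(\mathbf J,u)$ be the supremum of $|M(\mathbf J,u')|$ over all $u'$ such that each $u_i'$ lies in the same cube of level $2\ell$ as $u_i$. This quantity depends only on the chain.

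We now generate a chain in a second way. Choose $J_m$ at random with law $\PP$. Independently, for each $i\ge2$ and each cube $J'\subseteq U$ of level $n_i+2\ell$, choose a subcube $s_i(J')$ of level $n_{i-1}$ with law $\PP(\cdot\mid J')$. If $\PP(J')=0$, choose it arbitrarily. Given $u\in I_0^m$, define recursively $J_i'$ to be the cube of level $n_i+2\ell$ containing $a_{J_i}+\varpi^{n_i}u_i$, and $J_{i-1}=s_i(J_i')$.

When $u$ is uniform, a given chain with $\PP(J_1')>0$ arises with probability
\[
\PP(J_m)\,q^{-2\ell m}\prod_{i\ge2}\PP(J_{i-1}\mid J_i').
\]
Its probability under $\PP$ is the same expression with $\prod_i\PP(J_i'\mid J_i)$ in place of $q^{-2\ell m}$. If $J_1'$ meets $G$, then regularity gives $\PP(J_i'\mid J_i)\le q^{2\tau\ell}q^{-2\ell}$ for every $i$. So we can fix $J_m$ and the maps $s_i$ in such a way that
\begin{equation}\label{resample}
\E_\PP\1_G|M|\le q^{2m\tau\ell}\,\E_{u\in I_0^m}M^*(\mathbf J(u),u).
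\end{equation}

The cube $J_i(u)$ depends only on $u_{i+1},\dots,u_m$, and in particular not on $u_i$. Hence, with $F_i(u)=h_i(a_{J_i(u)}+\varpi^{n_i}u_i)$, we have
\[
M(\mathbf J(u),u)=\E_{v\in B_1}\prod_iF_i(u+R_i(v)e_i).
\]
Here $u_i$ ranges over all of $\K$ in the definition of $F_i$, and $F_i$ is zero when another coordinate leaves $I_0$. The function $F_j$ is $(\ell-1)$-balanced in $u_j$. Theorem \ref{sobolev} gives $\E_u|M(\mathbf J(u),u)|\lesssim q^{m\tau\ell-\sigma\ell}$.

If $\K$ is non-archimedean, then $M^*=|M|$. Otherwise, passing from $u$ to $u'$ changes the integrand only if some $u_i+R_i(v)$ is within $O(2^{-2\ell})$ of the boundary of a cube of level $\ell$. For each $v$ this happens for a proportion $O(2^{-\ell})$ of the $u$, and $2^{-\ell}\le q^{-\sigma\ell}$. In both cases \eqref{resample} is $O(q^{(3m\tau-\sigma)\ell})$. This proves \eqref{relative}.

\step4 \emph{The main term.}
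Let $\ell_0\ge0$ be the least integer with $C_1q^{-\sigma(\ell_0+1)/2}\le\theta$. Then $q^{\ell_0}\le(C_1/\theta)^{2/\sigma}$. We now fix $\tau$ so small that $q^{\tau(\ell_0+w_0)}\le1+\theta$. In the uniform case this choice does not depend on $q$.

If $\K$ is non-archimedean, let $G'=G$. Otherwise remove from $G$ the points whose cube of level $n_i+w_0$ touches the boundary of their cube of level $n_i$, for some $i$, and call the rest $G'$. By \eqref{compare}, $\PP(G')\ge1-O(\theta)$. For $x\in G'$ and $y\in B_r$, the point $x+P_i(y)$ lies in the cube $J_i(x)$ of level $n_i$ containing $x$.

By \eqref{frostman}, the function $\phi_i=1+\theta-E_{n_i+\ell_0}g_i$ is nonnegative. Moreover
\[
\E_\PP(E_{n_i}\phi_i)=1+\theta-\PP(G)=O(\theta).
\]
Fix $y\in B_r$. On $G'$, the function $\phi_i(x+P_i(y))$ is bounded by a sum of at most four functions $\phi_i(x+z)\1_{x+z\in J_i(x)}$, where translation by $z$ permutes the cubes of level $n_i+\ell_0$. Applying \eqref{compare} to each of them gives $\E_\PP\1_{G'}\phi_i(x+P_i(y))=O(\theta)$.

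Since $T_{\ell_0}(x)\ge1-\sum_i\E_y\phi_i(x+P_i(y))$, this and \eqref{relative} give $\E_\PP\1_{G'}(1-T)_+=O(\theta)$. So $T\ge1-\sqrt\theta$ on a set $G''\subseteq G'$ with $\PP(G'')\ge1-O(\sqrt\theta)$. For $x\in G''$ we have $f_{n_i}(x+P_i(y))=f_{n_i}(x)$, and hence
\[
\E_{y\in B_r}\prod_i\1_S(x+P_i(y))\ge(1-\sqrt\theta)\prod_if_{n_i}(x).
\]
Finally, H\"older's inequality and \eqref{reciprocal} give
\[
\mu(G'')^{m+1}\le\Bigl(\int_{G''}\prod_if_{n_i}\Bigr)\prod_i\int_S\frac1{f_{n_i}}\le\mu(U)^m\int_{G''}\prod_if_{n_i}.
\]
Thus $\cN_S(r)\ge(1-O(\sqrt\theta))\varepsilon^{m+1}\mu(B_N)r$, and Theorem \ref{main} follows. \qed

\section{Small scales}\label{smallsec}

We use the following qualitative theorem of Bergelson, Leibman and McCutcheon \cite{BLM}; for $Z=\Z$ it is in \cite{BL}. Let $Z$ be $\Z$ or $\F_p[t]$, and let $\phi_1,\dots,\phi_m:Z\to Z^D$ be polynomial maps vanishing at $0$. Then every subset of $Z^D$ of positive upper Banach density contains $b,b+\phi_1(n),\dots,b+\phi_m(n)$ for some $b$ and some $n\ne0$. By the usual compactness argument, for each $\alpha>0$ there are finite sets $\Omega\subset Z^D$ and $W\subset Z\setminus\{0\}$ such that every subset of $\Omega$ of density at least $\alpha$ contains such a configuration with $n\in W$.

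We transfer this to $\K$ by an averaging argument of Varnavides type. For $\K=\R$ compare \cite{BHMP}.

\begin{lemma}\label{qualitative}
Let $E\subseteq I_0$ have relative measure at least $\alpha>0$, and let $R_i(y)=\sum_{j=1}^da_{ij}y^j$ with $|a_{ij}|\le M$. Then the pairs $(x,y)\in I_0\times B_1$ with $x,x+R_1(y),\dots,x+R_m(y)\in E$ have measure at least $c(\K,m,d,M,\alpha)>0$.
\end{lemma}

\begin{proof}
The field $\K$ contains a ring $Z$ as above. Let $e_{ij}$ be a basis of $Z^{md}$ and put $\phi_i(n)=\sum_jn^je_{ij}$. Choose $\Omega$ and $W$ for the density $\alpha/4$. Define a $Z$-linear map $\pi_y:Z^{md}\to\K$ by $\pi_y(e_{ij})=a_{ij}y^j$, so that $\pi_y(\phi_i(n))=R_i(ny)$.

Take $\rho$ so small that $WB_\rho\subseteq B_1$ and that $\E_{x\in I_0}\1_E(x+\pi_y(b))\ge\alpha/2$ for all $y\in B_\rho$ and $b\in\Omega$. Fix $y\in B_\rho$. For a proportion at least $\alpha/4$ of the $x\in I_0$, the set $\{b\in\Omega:x+\pi_y(b)\in E\}$ has density at least $\alpha/4$. Therefore
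\[
\sum_{n\in W}\mu\{x\in E:x+R_i(ny)\in E\text{ for all }i\}\ge\frac{\alpha\mu(I_0)}{4|\Omega|}.
\]
Integrate over $y\in B_\rho$ and change variables in each term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
By Corollary \ref{power} we may assume that $N\le(2/\varepsilon)^C$. Some cube of level $0$ meets $S$ in relative measure $\varepsilon'\gtrsim\varepsilon$. After translating and discarding the rest of $S$, we may assume that $S\subseteq I_0$. It then suffices to prove that $\cN_S(1)\ge\exp(-O(\varepsilon^{-\eta}))$. Let $f=\1_S$, $f_n=E_nf$, and
\[
\Theta_k(g)=\int g(x)\,\E_{y\in B_{q^{-k}}}\prod_ig(x+P_i(y))\,d\mu(x)\qquad(k\ge1).
\]

\step1 We show that there is a constant integer $A\ge2$ with
\begin{equation}\label{coarse}
|\Theta_k(f)-\Theta_k(f_{Ak})|\lesssim q^{-2k}.
\end{equation}
For a constant $w$, the polynomials $\varpi^wP_i(\varpi^kv)$ form a $\kappa$-family with $\kappa\gtrsim q^{-dk}$. Apply Corollary \ref{onedim} with all $n_i=-w$. In both $\Theta_k(f)$ and $\Theta_k(f_{2n})$, it lets us replace the last $m$ functions by $f_n$ at a cost $O(q^{O(k)-\sigma n})$. The results are $\int fM$ and $\int f_{2n}M$, where $M(x)=\E_y\prod_if_n(x+P_i(y))$.

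These differ by at most $\|M-E_{2n}M\|_{L^1(I_0)}$. This norm vanishes if $\K$ is non-archimedean. Otherwise it is $O(2^{-n})$, because for each $y$ the product is constant on all but a proportion $O(2^{-n})$ of the cubes of level $2n$. Taking $n$ to be a large multiple of $k$ proves \eqref{coarse}.

\step2 Fix $H\ge2$ with $\log A/\log H\le\eta/2$. Let $k_0=\lceil C_0\log(2/\varepsilon)\rceil$ with $C_0$ large in terms of $H$. Put $k_j=A^jk_0$ and $\alpha_j=\max f_{k_j}$. Since $\varepsilon'\le\alpha_j\le1$, there is $j\le\log_H(1/\varepsilon')$ with $\alpha_{j+1}\le H\alpha_j$.

Let $k=k_j$, so that $k\lesssim\varepsilon^{-\eta}$. Choose a cube $J$ of level $k$ on which $f_k=\alpha_j$. The set $\{x\in J:f_{Ak}(x)\ge\alpha_j/2\}$ has relative measure at least $1/(2H)$. The polynomials $\varpi^{-k}P_i(\varpi^kv)$ have bounded coefficients, since $P_i(0)=0$. Rescaling $J$ to $I_0$ and applying Lemma \ref{qualitative}, we get
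\[
\Theta_k(f_{Ak})\gtrsim_H\varepsilon^{m+1}q^{-k}.
\]
By \eqref{coarse} and the choice of $k_0$, it follows that $\Theta_k(f)\ge q^{-2k}$. Hence $\cN_S(1)\ge q^{-k}\Theta_k(f)\ge q^{-3k}$, as required.
\end{proof}

\section{Examples}\label{examples}

\subsection{The number of exceptional scales}
We use a digit construction in the manner of Ruzsa \cite{R}. Let $\K=\mathbb Q_p$ with $p>81$, let $m=1$ and $P_1(y)=y^d$ with $d=p-1$, and let $N=p^{dl}$ with $l\ge n$. Let $S$ consist of the $x\in B_N$ whose digit at $p^{-dk}$ is odd for every $k$ with $l-n<k\le l$. Its density $\varepsilon$ lies between $3^{-n}$ and $2^{-n}$.

If $|y|=p^k$ for such a $k$, then adding $y^d$ increases that digit by one. So $\cN_S(r)\le Np^{l-n}$ for all $r\le p^l$. For large $n$, \eqref{popular} therefore fails at the top $n/2\gtrsim\log(1/\varepsilon)$ scales. Also $\cN_S(N^{1/d})\le\varepsilon^{\log p/\log3}N^{1+1/d}$. So the exponent in Corollary \ref{power} cannot be $m+1$, or any other function of $m$ alone.

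\subsection{The threshold on $N$}

\begin{proposition}
Let $\K=\R$ and $\mathcal P=\{y,\,2y+y^2\}$. For every small $\varepsilon$ there is $S\subseteq[0,1]$ with $\mu(S)\ge\varepsilon^{1/2}$ and $\cN_S(r)\le\exp(-c\log^2(1/\varepsilon))$ for all $r$. In particular, no power bound holds in the range $1\le N\le\varepsilon^{-1/2}$.
\end{proposition}

\begin{proof}
Put $\rho_j=2^{-(3/2)^j}$ and $M_j=\lceil\rho_j/\rho_{j+1}\rceil$. Choose $j_0$ so that $\rho_j^2\le\rho_{j+1}/10$ for $j\ge j_0$. By Behrend's theorem \cite{Beh}, there is $A_j\subseteq\{1,\dots,M_j\}$ of density at least $\exp(-O(\sqrt{\log M_j}))$ with no nontrivial three-term arithmetic progression. Let
\[
S_j=\rho_{j+1}\bigl(A_j+3M_j\Z+[0,\tfrac1{10}]\bigr).
\]
Suppose that $x$, $x+y$ and $x+2y+y^2$ lie in $S_j$, with $|y|\le\rho_j$. Let $a_0,a_1,a_2$ be the corresponding elements of $A_j+3M_j\Z$. Then $|a_0-2a_1+a_2|\le3/10$, so this integer vanishes. By the choice of $A_j$, the $a_i$ are congruent modulo $3M_j$. As $|a_1-a_0|<3M_j$, we get $a_0=a_1$, and hence $|y|\le\rho_{j+1}$.

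Intersect $[0,\rho_{j_0}]$ with independent random translates of the periodic sets $S_j$, for $j_0\le j<J$. Some outcome $S$ has measure at least $\exp(-O(\sqrt{\log(1/\rho_J)}))$. Every progression in $S$ has $|y|\le\rho_J$, so $\cN_S(r)\le\rho_J$. Choose $J$ so that $\log(1/\rho_J)$ is comparable to a small multiple of $\log^2(1/\varepsilon)$.
\end{proof}

\subsection{Degrees divisible by the characteristic}
Let $\K=\F_q((t))$ have characteristic $p$, and write $x=\sum_jx_jt^j$. The divisibility condition in \eqref{hyp} is necessary for Theorem \ref{sobolev}. Indeed, suppose that $p\mid d_j$, and take $R_j(v)=v^{d_j}$ and $F_i=1$ for $i\neq j$. Let $F_j$ be a nontrivial character of the coefficient of $t^\ell$ in the $j$th variable, where $p\nmid\ell$. Then $F_j$ is $\ell$-balanced, but the average has modulus $1$.

For Corollary \ref{power} the obstacle is the corners problem. Take $q=2$, $\mathcal P=\{y^2,\,ty^4\}$ and $N=2^{4l}$. The homomorphism
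\[
x\mapsto\bigl((x_{2j})_{-l\le j<n-l},\ (x_{4j+1})_{-l\le j<n-l}\bigr)
\]
maps $B_N$ onto $\F_2^n\times\F_2^n$. It sends $y^2$ to $(\bar y,0)$ and $ty^4$ to $(0,\bar y)$, where $\bar y=(y_j)_{-l\le j<n-l}$. So the preimage $S$ of a corner-free set has $\cN_S(N^{1/4})\le2^{-n}N^{5/4}$. A power bound for this pair would therefore force corner-free subsets of $\F_2^n\times\F_2^n$ to have density $O(2^{-cn})$. As far as we know this is open; see \cite{JLLOS} for a bound of the form $\exp(-n^c)$.

\end{document}
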